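\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,tabularx,array,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\GS}{\mathsf{GS}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\Proj}{\mathsf P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
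\newcommand{\ulim}{\lim\nolimits_{\cU}}
\newcolumntype{Y}{>{\raggedright\arraybackslash}X}
\title{\textbf{Matching Query Bounds for Spherical Spin Glasses Above the Algorithmic Threshold}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
How much of a random polynomial must be read in order to reach a given value on
the sphere? For every spherical mixed $p$-spin model of finite degree $P$ in
dimension $N$, we give variational formulas for thresholds
$E_2\le E_3\le\dots\le E_P=\OPT$ with the following property. Reaching an energy
strictly between $E_{d-1}$ and $E_d$ takes $\Theta(N^d)$ function values, or
$\Theta(N^{d-1})$ gradients. The lower bound allows arbitrary adaptive linear
measurements of the coefficients, exact arithmetic, randomization, and unlimited
computation. Without an external field, $E_2$ is the threshold $\ALG$ of Lipschitz
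algorithms. Whenever $\ALG<\OPT$, a bounded number of fifth-order queries exceeds
$\ALG$, whereas approaching $\OPT$ requires $\Theta(N^P)$ measurements. In the pure
$p$-spin model with $p\ge3$, exceeding $\ALG$ by a small constant takes
$\Theta(N^{\min\{p,5\}})$ measurements. The proof extends the analysis of static
Gaussian tensors through their innovations to budgets at which the queries span the
whole space. A list of subexponentially many directions replaces the query span.
\end{abstract}

\section{Introduction}\label{sec:intro}
Consider maximizing a Gaussian random polynomial $H$ of degree $P$ over the unit
sphere of $\R^N$, given exact access to its values or derivatives. When the
covariance of $H$ is $\xi(\ip xy)/N$, this is the spherical mixed $p$-spin model, a
standard average-case model of nonconvex optimization. Its maximum converges to a
constant $\OPT$~\cite{chensen,jt}. If $H$ has no linear term, a bounded number of
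Hessian or gradient queries reaches every energy below
\[
 \ALG=\int_0^1\sqrt{\xi''(q)}\,dq
\]
\cite{subag,ems}. Often $\ALG<\OPT$; this is so for every homogeneous model of degree
at least three. At the other extreme, reading all $\Theta(N^P)$ coefficients suffices
to reach $\OPT$.

We ask what the energies between these two values cost. Huang and
Sellke~\cite{hs,hsmulti} proved that algorithms with Lipschitz dependence on the
coefficients stop at $\ALG$. Their hypothesis restricts how the input is processed.
An algorithm that makes polynomially many queries and treats the answers arbitrarily
need not satisfy it. Their theorem therefore does not decide whether a vanishing
fraction of the input suffices to pass $\ALG$, or even to approach $\OPT$.

\paragraph{Main result.}
We determine the query complexity up to constant factors at every energy between
$\ALG$ and $\OPT$, apart from finitely many thresholds $E_d$. They are defined
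in~\eqref{eq:Ed}. If $Q_N^{(r)}(E)$ is the number of calls to an order-$r$ derivative
oracle needed to reach energy $E$, then for $d\ge3$,
\begin{equation}\label{eq:intro}
 E_{d-1}<E<E_d\quad\Longrightarrow\quad
 Q_N^{(r)}(E)=\Theta\bigl(N^{\max\{d-r,0\}}\bigr).
\end{equation}
An optimal method walks from the origin to the sphere in a bounded number of
orthogonal steps, each of which maximizes a Taylor polynomial of degree $d$.

We also locate the thresholds. If $\ALG<\OPT$, then $E_5>\ALG$ and $E_{P-1}<\OPT$.
For $P\ge6$, algorithms that read a vanishing fraction of the input thus stop at a
new energy strictly between $\ALG$ and $\OPT$. The order five is sharp: $E_4=\ALG$ in
every pure model of degree at least five. In those models a bounded number of
gradients reaches $\ALG-\eps$, while $\ALG+\eps$ takes $\Theta(N^4)$ gradients for
small $\eps$.

\paragraph{Why a large budget is the main difficulty.}
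Our starting point is an idea of Zhang et al.~\cite{source}, developed for
worst-case stationarity lower bounds. An exact query to a fixed Gaussian tensor is
charged only for its innovation, the component orthogonal to the earlier
observations. A rank-one tensor then stays hidden as long as its projection onto the
observed tensor space is small. They bound this projection by the angle between a
planted direction and the span of the query points. In our range of budgets the query
points may span $\R^N$. Moreover, nothing is planted: the relevant rank-one tensors
are built from the algorithm's own output. We need substitutes for the query span and
for their fixed schedule of disclosures.

\paragraph{Construction and proof ideas.}
There are four steps.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item Resampling the innovations produces a Gaussian tensor that is independent of the
transcript. It nearly agrees with the true tensor on every product tensor whose
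observed projection is small.
\item Every observed space of dimension $o(N^{d+1})$ has a list of $e^{o(N)}$ unit
vectors with the following property. A product tensor with $d+1$ factors nearly
orthogonal to the list has a small observed projection.
\item We split the output into orthogonal increments, according to when they can
first be computed from the transcript and $o(N)$ bits of advice. By (i) and (ii),
Taylor terms of order above $d$ behave like unobserved noise along this path.
\item The remaining terms form a spin glass of degree $d$ on each increment. We
control its ground state from both sides, uniformly over the preceding path. This
gives the same formula for the algorithm and for the lower bound.
\end{enumerate}

\section{Problem formulation and main results}\label{sec:main}
A \emph{mixture} is a polynomial $\xi(t)=\sum_{p=1}^P\gamma_p^2t^p$. Fix one with
$P\ge2$ and $\gamma_P>0$. Let $\cT=\bigoplus_{p=1}^P(\R^N)^{\otimes p}$, with its
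Euclidean inner product. For $A\in\cT$ put
\[
 H_A(x)=N^{-1/2}\sum_{p=1}^P\gamma_p\ip{A^{(p)}}{x^{\otimes p}}.
\]
The Hamiltonian with mixture $\xi$ is $H=H_G$, where $G$ is a standard Gaussian in
$\cT$. Its covariance is $\xi(\ip xy)/N$, and its linear term is called the external
field.

For a mixture $\zeta$, let $\GS(\zeta,\Delta)$ be the limit of the expected maximum of
its Hamiltonian over $\|w\|^2=\Delta$. Thus $\OPT=\GS(\xi,1)$. By
\cite[Theorem~1]{chensen}, rescaled to this radius,
\begin{equation}\label{eq:CS}
 \GS(\zeta,\Delta)=\frac12\inf_\phi\Bigl\{\zeta'(0)\phi(0)
 +\int_0^\Delta\Bigl(\zeta''\phi+\frac1\phi\Bigr)\Bigr\}.
\end{equation}
The infimum is over positive, continuous, concave, nonincreasing functions on
$[0,\Delta]$, and it is attained if $\zeta\ne0$ and $\Delta>0$. The deterministic
field used in~\cite{chensen} is equivalent to a Gaussian one by rotation invariance.

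\paragraph{Oracle and algorithms.}
An \emph{order-$r$ call} at $x\in\R^N$ returns $H(x),\nabla H(x),\dots,\nabla^rH(x)$.
A \emph{measurement} chooses any $a\in\cT$ and returns $\ip Ga$. All answers are
exact. Queries and the output $x$ are Borel functions of the earlier answers and of a
seed independent of $G$. The output is a unit vector. Let $Q_N^{(r)}(E)$ and
$Q_N^{\rm lin}(E)$ be the least caps on the numbers of calls and of measurements,
respectively, that allow $\Pr\{H(x)\ge E\}\ge2/3$. The probability is over $G$ and the
seed.

\paragraph{The thresholds.}
Fix $d\ge1$ and points $0=q_0<\dots<q_K\le1$. Write $\Delta_j=q_{j+1}-q_j$. Starting
from $\kappa_0=\xi'(0)$, define
\begin{equation}\label{eq:zeta}
 \zeta_j(t)=\kappa_jt+\sum_{b=2}^d\frac{\xi^{(b)}(q_j)}{b!}t^b,\qquad
 \kappa_{j+1}=\int_0^{\Delta_j}\bigl(\xi''(q_j+t)-\zeta_j''(t)\bigr)\,dt .
\end{equation}
The terms that are truncated in one step thus return as an external field in the next
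step. Set
\begin{equation}\label{eq:Ed}
 E_d=\sup_{K\ge1}\ \sup_{0=q_0<\dots<q_K=1}\ \sum_{j=0}^{K-1}\GS(\zeta_j,\Delta_j).
\end{equation}

\begin{theorem}[Matching query bounds]\label{thm:main}
Fix $\xi$, $d\ge1$ and $\eps>0$.
\begin{enumerate}[label=(\alph*)]
\item A deterministic algorithm, whose number of order-$d$ calls does not depend on
$N$, achieves $H(x)\ge E_d-\eps$ with probability tending to one.
\item If $d\ge2$, there is $\delta>0$ such that, for all large $N$, every algorithm
with at most $\delta N^{d+1}$ measurements satisfies
$\Pr\{H(x)\ge E_d+\eps\}\le e^{-\delta N}$.
\end{enumerate}
Consequently $E_d$ is nondecreasing in $d$ and equals $\OPT$ for $d\ge P$. If $d\ge3$
and $E_{d-1}<E<E_d$, then $Q_N^{\rm lin}(E)=\Theta(N^d)$, and~\eqref{eq:intro} holds
for every fixed $r\ge0$.
\end{theorem}

\begin{theorem}[Location of the thresholds]\label{thm:location}
Suppose that $\gamma_1=0$.
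\begin{enumerate}[label=(\alph*)]
\item $E_1=E_2=\ALG$.
\item If $\ALG<\OPT$, then $E_5>\ALG$ and $E_{P-1}<\OPT$.
\item If $\xi(t)=t^p$ with $p\ge3$, and $k=\min\{p,5\}$, then $E_{k-1}=\ALG<E_k$.
\end{enumerate}
\end{theorem}

Parts (a) and (b) give a dichotomy for the energy $\OPT-\eps$ with $\eps$ small and
fixed. Either a bounded number of gradients suffices, or the number of measurements
must be proportional to the size of the input.

\paragraph{Notation.}
$C$ denotes constants that depend only on the mixture and on $d$, and $\Proj_V$ is the
orthogonal projection onto $V$. A \emph{product tensor} is
$y=y_1\otimes\dots\otimes y_p\in\cT$ with all $\|y_i\|\le1$. Put
$\|A\|_\inj=\sup_y|\ip Ay|\le\|A\|$, with the supremum over product tensors. A standard
net argument gives
\begin{equation}\label{eq:inj}
 \E\|G\|_\inj^2\le CN,\qquad \Pr\{\|G\|_\inj>C\sqrt N\}\le e^{-N}.
\end{equation}
On the unit ball, all derivatives of $H_A$ have operator norm at most
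$C\|A\|_\inj/\sqrt N$. A vector $w$ is \emph{$\eta$-orthogonal} to a set if
$|\ip we|\le\eta$ for each $e$ in the set.

\section{Related work}\label{sec:related}
\paragraph{Algorithms that reach the algorithmic threshold.}
Subag~\cite{subag} reaches $\ALG$ by short orthogonal steps along top Hessian
eigenvectors. Message passing reaches the same energy with gradients~\cite{ems}. For
the pure model, $\ALG=2\sqrt{(p-1)/p}$ is the threshold energy of~\cite{abc}. Our
algorithm is a version of Subag's with long steps and higher-order models.
See~\cite{survey} for a recent survey.

\begin{table}[t]
\caption{Optimization of spherical models without an external field. Attainable
energies are stated up to an arbitrarily small constant.}
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabularx}{\textwidth}{@{}lYY@{}}
\toprule
\textbf{Result}&\textbf{Algorithms}&\textbf{Conclusion}\\
\midrule
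\cite{subag,ems}&$O(1)$ Hessians or gradients&Reach $\ALG$\\
\cite{hs,hsmulti}&Lipschitz in the coefficients&Cannot exceed $\ALG$\\
\textbf{Theorem~\ref{thm:main}(a)}&$O(N^d)$ function values&Reach $E_d$\\
\textbf{Theorem~\ref{thm:main}(b)}&Any, with $o(N^{d+1})$ measurements, $d\ge2$&Cannot exceed $E_d$\\
\textbf{Theorem~\ref{thm:location}(b)}&Any, when $\ALG<\OPT$&$\Theta(N^P)$ measurements near $\OPT$\\
\textbf{Theorem~\ref{thm:location}(c)}&Any, pure $p$-spin model&$\Theta(N^{\min\{p,5\}})$ just above $\ALG$\\
\bottomrule
\end{tabularx}
\end{table}

\paragraph{Hardness for stable algorithms.}
Gamarnik, Jagannath and Wein~\cite{gjw} separate low-degree polynomials from $\OPT$ in
pure even models. The branching overlap gap property gives the sharp threshold for
Lipschitz algorithms~\cite{hs,hsmulti}. It has recently been applied to random
polynomial equations~\cite{ms}. The Lipschitz class includes stable methods with
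boundedly many higher-order calls. Theorem~\ref{thm:location}(b) shows that, for
fifth-order methods, the conclusion fails without stability.

\paragraph{Adaptive linear observations.}
Query lower bounds are known for principal components of matrices~\cite{ser} and for
adaptive matrix sensing~\cite{kw}. Feige et al.~\cite{cliques} study the analogous
tradeoff between queries and solution quality for cliques in random graphs.
Conditioning a Gaussian array on adaptive linear observations is also basic to the
analysis of message passing~\cite{bolthausen}. From Zhang et al.~\cite{source} we take
the combination of innovations with a projection bound for rank-one tensors. They
compare transcript laws in relative entropy. We use a coupling, because we need a
statement that holds for all product tensors at once.

\paragraph{Other ingredients.}
Uniform concentration through orthogonal replicas is due to Subag~\cite{landscapes}.
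Assembling a configuration from the ground states of successive bands appears there
and in~\cite{constructive}. The only spin glass results that we use without proof
are~\eqref{eq:CS}, its optimality conditions~\cite{chensen}, and the existence of
nearly orthogonal near-maximizers~\cite{constructive}. Lemma~\ref{lem:list} is in the
spirit of hypergraph containers~\cite{bms,st}. Its proof uses the Gaussian shift
argument for the dual Sudakov inequality~\cite{lt} and an energy increment as
in~\cite{fk}. Replacing a regularity argument by projections in an ultralimit follows
a pattern familiar from combinatorics~\cite{es}.

\section{Gaussian innovations and a piecewise Taylor algorithm}\label{sec:upper}
\subsection{Resampling the innovations}
A \emph{procedure} is any adaptive sequence of measurements with a finite cap. Its
\emph{record} consists of its seed and its answers. Let $\Pi$ be the projection onto
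the span of the measured tensors. With an independent copy $G'$ of $G$, define the
\emph{resampled tensor}
\[
 Z=(I-\Pi)G+\Pi G'.
\]

\begin{lemma}[Innovation comparison]\label{lem:innov}
The tensor $Z$ is a standard Gaussian, independent of the record. For every $\eps>0$
there is $\eta>0$, depending only on $\eps$ and $P$, such that the following holds with
probability at least $1-Ce^{-N}$. Every product tensor $y$ with $\|\Pi y\|^2\le\eta$
satisfies $|\ip{G-Z}y|\le\eps\sqrt N$.
\end{lemma}

The proof is in Appendix~\ref{app:lists}.

\subsection{Old and new terms on a band}
Fix $q,\Delta\ge0$ and $\Delta'>0$ with sum at most one. A \emph{frame} is an
orthogonal pair $(c,v)$ with $\|c\|^2=q$ and $\|v\|^2=\Delta$. Its band is
$\Sigma=\{w\perp c,v:\|w\|^2=\Delta'\}$. Expand
\[
 H_A(c+v+w)=\sum_{a,b\ge0}H_A^{a,b}(w),\qquad
 H_A^{a,b}(w)=\frac{\nabla^{a+b}H_A(c)[v^{\otimes a},w^{\otimes b}]}{a!\,b!}.
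\]
For $w,w'\perp c,v$, the covariance of $H(c+sv+tw)$ and $H(c+s'v+t'w')$ is
$\xi(q+\Delta ss'+\ip w{w'}tt')/N$. Hence, for a fixed frame, the processes
$H_G^{a,b}$ are independent on $\{c,v\}^\perp$, with covariances
\begin{equation}\label{eq:cov}
 \frac{\xi^{(a+b)}(q)}{N\,a!\,b!}\,\Delta^a\ip w{w'}^b .
\end{equation}
Take disjoint index sets $\mathsf O\subseteq\{(a,b):b\ge2\}$ and
$\mathsf M\subseteq\{(a,b):b\ge1\}$. Let $O_A$ and $M_A$ be the corresponding sums of
the terms $H_A^{a,b}$, and let $\zeta$ be the mixture of $O_G+M_G$ given
by~\eqref{eq:cov}. For a subspace $U$ define
\[
 F(A;c,v,U)=\E_{\widetilde G}\max_{w\in\Sigma\cap U^\perp}
 \{O_A(w)+M_{\widetilde G}(w)\},
\]
where $\widetilde G$ is a standard Gaussian. The maximum is $C/\sqrt N$-Lipschitz in
$A$ and in $\widetilde G$.

\begin{lemma}[Uniform band estimates]\label{lem:band}
Fix these data, $\eps>0$ and an integer $n_0$. There is a constant $C_\eps$ such that,
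for large $N$, with probability at least $1-Ce^{-N}$, every frame has the following
properties.
\begin{enumerate}[label=(\roman*)]
\item Some $D\in\cT$ with $\|D\|<C_\eps\sqrt N$ satisfies
$F(G-D;c,v,\{0\})<\GS(\zeta,\Delta')+\eps$.
\item $F(G;c,v,U)\ge\GS(\zeta,\Delta')-\eps$ whenever $\dim U\le n_0$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:band}. Outside that appendix we always take
\begin{equation}\label{eq:OM}
 \mathsf O=\{b\ge2,\ a+b\le d\},\qquad \mathsf M=\{1\le b\le d,\ a+b>d\}.
\end{equation}
Then $O_G$ is determined by $v$ and the order-$d$ answer at $c$. For
$(q,\Delta,\Delta')=(q_j,\Delta_j,\Delta_{j+1})$, summing~\eqref{eq:cov} over $a$ shows
that $\zeta=\zeta_{j+1}$.

Now let $v_0,\dots,v_{K-1}$ be orthogonal vectors with $\|v_j\|^2=\Delta_j$, and put
\[
 c_j=\sum_{i<j}v_i,\qquad
 h_j(w)=\sum_{b=1}^d\frac{\nabla^bH(c_j)[w^{\otimes b}]}{b!}.
\]
In the frame $(c_j,v_j)$ we have the exact identities
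\begin{align}
 H(c_{j+1})-H(c_j)&=h_j(v_j)+\sum_{a>d}H_G^{a,0},\label{eq:step}\\
 h_{j+1}(w)&=\ip{\nabla h_j(v_j)}w+O_G(w)+M_G(w).\label{eq:next}
\end{align}

\subsection{The algorithm}
Start at $c_0=0$. For $j=0,\dots,K-1$, make an order-$d$ call at $c_j$. Let $v_j$
maximize $h_j(w)$ subject to $\|w\|^2=\Delta_j$ and $w\perp U_j$, where $U_0=\{0\}$ and
\[
 U_{j+1}=\Span\{v_0,\dots,v_j,\nabla h_j(v_j)\}.
\]
Break ties lexicographically, and return $c_K$.

\begin{proposition}\label{prop:alg}
For fixed $0=q_0<\dots<q_K\le1$ and $\eps>0$, with probability tending to one,
$H(c_K)\ge\sum_j\GS(\zeta_j,\Delta_j)-\eps$.
\end{proposition}
\begin{proof}
The polynomial $h_0$ has mixture $\zeta_0$, so $h_0(v_0)\to\GS(\zeta_0,\Delta_0)$ in
probability.

Let $Z$ be the resampled tensor after the call at $c_j$. At that time $v_j$, $U_{j+1}$
and $O_G$ are functions of the record. The points $c_0,\dots,c_j$ lie in
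$X=\Span\{v_0,\dots,v_{j-1}\}$. So every measured tensor is a combination of product
tensors with at most $d$ factors outside $X$. For $w\perp U_{j+1}$ and $a+b>d$, the
term $H_G^{a,b}(w)$ pairs $G$ with product tensors that have at least $d+1$ factors in
$X^\perp$. These are orthogonal to all measured tensors, and therefore
$H_G^{a,b}(w)=H_Z^{a,b}(w)$.

Given the record, the remainder in~\eqref{eq:step} is thus a centered Gaussian of
variance at most $\xi(1)/N$. On the feasible set of the next step,
\eqref{eq:next} reads $h_{j+1}=O_G+M_Z$. By Gaussian concentration in $Z$, the
difference $h_{j+1}(v_{j+1})-F(G;c_j,v_j,U_{j+1})$ tends to zero in probability. Apply
Lemma~\ref{lem:band}(ii) and sum~\eqref{eq:step}.
\end{proof}

For $d=1$ the set $\mathsf O$ is empty, and Lemma~\ref{lem:band}(ii) is immediate from
the definition of $\GS$. The proof of Lemma~\ref{lem:band} will use
Proposition~\ref{prop:alg} only in this case.

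\section{What polynomially many measurements leave hidden}\label{sec:hiding}
\subsection{A short list in place of the query span}
\begin{lemma}[Lists for observed spaces]\label{lem:list}
For all $\eta,\beta>0$ there is $\delta>0$ such that the following holds for large $N$.
To each orthogonal projection $\Pi$ on $\cT$ of rank at most $\delta N^{d+1}$ one can
measurably assign a list $\cN(\Pi)$ of at most $e^{\beta N}$ unit vectors, such that
\[
 \|\Pi y\|^2\le(2P+3)\eta
\]
for every product tensor $y$ with at least $d+1$ factors $\eta$-orthogonal to
$\cN(\Pi)$. The list is empty if $\Pi$ vanishes on the summands of degree above $d$.
\end{lemma}

Since $\eta$ does not depend on $\beta$, rank $o(N^{d+1})$ gives lists of length
$e^{o(N)}$ for each fixed $\eta$. The proof is in Appendix~\ref{app:lists}.

We also need a simpler fact about one tensor $D\in\cT$. For each degree $p$ and slot
$i$, view $D^{(p)}$ as a linear map $D_{p,i}$ of its $i$th argument. Choose measurably
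an orthonormal eigenbasis of $D_{p,i}^\top D_{p,i}$. Let $\mathcal L(D)$ be the union of
these bases, which has at most $P^2N$ elements. The eigenvalues of each
$D_{p,i}^\top D_{p,i}$ sum to at most $\|D\|^2$. Hence, for product tensors $y$,
\begin{equation}\label{eq:flat}
 \text{some factor of $y$ is $\eta$-orthogonal to }\mathcal L(D)
 \quad\Longrightarrow\quad|\ip Dy|\le\eta\|D\|.
\end{equation}

\subsection{Vectors computable with sublinear advice}\label{sec:advice}
Suppose that Theorem~\ref{thm:main}(b) fails for some $\eps>0$. For each $n$ there are
then $N=N_n\ge n$ and an algorithm with exactly $T\le N^{d+1}/n$ measurements whose
output $x$ satisfies
\begin{equation}\label{eq:contra}
 \Pr\{H(x)\ge E_d+\eps\}>e^{-N/n}.
\end{equation}
Until the contradiction is reached, events and random variables are sequences indexed
by $n$. The $n$th probability space carries $G$, $G'$ and the seed.

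Call an event \emph{negligible} if, for some $c>0$, its probability is at most
$e^{-cN}$ for all large $n$. Negligible events form an ideal in the Boolean algebra of
events, and the success event in~\eqref{eq:contra} is not negligible. Fix an
ultrafilter $\cU$ that contains the success event and the complement of every
negligible event. A statement holds \emph{along $\cU$} if its event belongs to $\cU$.
Each real random variable $X$ has a limit $\ulim X\in[-\infty,\infty]$, the unique
point each of whose neighborhoods contains $X$ along $\cU$. Finite limits respect sums,
products and inequalities. By construction,
\begin{equation}\label{eq:success}
 \ulim H(x)\ge E_d+\eps .
\end{equation}

\emph{Advice} is any random positive integer $\alpha$ with
$\ulim N^{-1}\log\alpha=0$. It may depend on $G$ in any way. Fix an injective integer
code for finite sequences that grows polynomially at each fixed length. Finitely many
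pieces of advice can then be merged into one.

An \emph{advised procedure} is a family of procedures indexed by the positive integers,
together with advice $\alpha$ that selects one member. Its record, projection and
resampled tensor are those of the selected member, and $\alpha$ is included in the
record. We use the following transfer rule.
\begin{quote}
\textbf{(T)} If a statement fails for each fixed member with probability at most
$C'e^{-cN}$, with uniform constants $C',c>0$, then it holds along $\cU$ for the
selected member.
\end{quote}
Indeed, $\alpha\le e^{cN/2}$ along $\cU$, and the union of that many failure events is
negligible.

Equip the random vectors in $\R^N$ that satisfy $\ulim\|y\|<\infty$ with the
semi-inner product $\ulim\ip y{y'}$. Let $\mathcal H$ be the Hilbert space obtained by
identifying null vectors with zero and completing. For a record $R$, let
$\cV(R)\subseteq\mathcal H$ consist of the classes of vectors $f(R,\alpha)$, with $f$
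Borel and $\alpha$ advice. This is a closed linear subspace
(Appendix~\ref{app:path}). It gives a second rule.
\begin{quote}
\textbf{(L)} If a list of $e^{o(N)}$ unit vectors is a function of $R$, and
$w\perp\cV(R)$ in $\mathcal H$, then $\ulim\max_e|\ip we|=0$, where $e$ ranges over the
list.
\end{quote}
Indeed, the index of the maximizer is advice.

\subsection{An adapted decomposition of the output}
Fix $\theta\in(0,1)$ and $\eta>0$. The procedures below run part of the algorithm and
add at most $\theta^{-2}+1$ order-$d$ calls. Their projections have rank $o(N^{d+1})$,
so Lemma~\ref{lem:list} supplies lists of length $e^{o(N)}$ for this $\eta$.

\begin{proposition}[Adapted path]\label{prop:path}
There are a deterministic partition $0=q_0<\dots<q_K=1$ with $K\le\theta^{-2}+1$, and
orthogonal random vectors $v_0,\dots,v_{K-1}$ with $\|v_j\|^2=\Delta_j$, such that
$c_K=x$ in $\mathcal H$. Put $v_K=0$ and $\Delta_K=0$. For each $j<K$ there is an
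advised procedure, with record $R_j$ and projection $\Pi_j$, that has the following
properties.
\begin{enumerate}[label=(\roman*)]
\item Each member outputs a frame with squared norms $(q_j,\Delta_j)$ and makes an
order-$d$ call at the first vector of that frame. The selected member outputs
$(c_j,v_j)$.
\item $v_{j+1}\perp\cV(R_j)$ in $\mathcal H$.
\item Some random vector $u_j$, with $\|u_j\|\le\|v_j\|$ and
$\ulim\|v_j-u_j\|\le2\theta$, is $\eta$-orthogonal to $\cN(\Pi_j)$ along $\cU$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:path}. It follows the projection of $x$ onto
$\cV(R)$ as the algorithm runs. It stops when this projection has moved by more than
$\theta$, but before the list has detected the main part of the move.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Part (a) is Proposition~\ref{prop:alg} for a nearly optimal partition. That proposition
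also shows that $E_d\le\OPT$.

For part (b), continue in the setting of Section~\ref{sec:advice}. Fix
$\theta\in(0,1)$. Choose $\eta$ so small that Lemma~\ref{lem:innov} gives error
$\theta^3\sqrt N$ whenever $\|\Pi y\|^2\le(2P+3)\eta$, and apply
Proposition~\ref{prop:path}. Fix $j<K$, work in the frame $(c_j,v_j)$, and write
$w=v_{j+1}$. Let $Z$ be the resampled tensor of the $j$th advised procedure.
By~\eqref{eq:inj} and (T), both $G$ and $Z$ have injective norm at most $C\sqrt N$ along
$\cU$.

\paragraph{Terms of order above $d$.}
We claim that, for $a+b>d$,
\begin{equation}\label{eq:replace}
 \ulim|H_G^{a,b}(w)-H_Z^{a,b}(w)|\le Ce_j,\qquad
 e_j:=\theta(\Delta_j+\Delta_{j+1}+\theta^2).
\end{equation}
In $\nabla^{a+b}H_{G-Z}(c_j)[v_j^{\otimes a},w^{\otimes b}]$, replace the copies of
$v_j$ by $u_j$ one at a time. Each error term has one argument $v_j-u_j$ and at least
$d\ge2$ further arguments, each of squared norm at most $\Delta_j+\Delta_{j+1}$. The
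total error has limit at most $C\theta(\Delta_j+\Delta_{j+1})$.

What remains is a bounded combination of terms $N^{-1/2}\ip{G-Z}y$, in which at least
$d+1$ factors of the product tensor $y$ equal $u_j$ or $w$. Both vectors are
$\eta$-orthogonal to $\cN(\Pi_j)$ along $\cU$. For $u_j$ this is
Proposition~\ref{prop:path}(iii), and for $w$ it follows from part (ii) and (L).
Lemmas~\ref{lem:list} and~\ref{lem:innov}, with (T), bound each term by $\theta^3$.
This proves~\eqref{eq:replace}.

For each fixed member, $\sum_{a>d}H_Z^{a,0}$ is conditionally a centered Gaussian of
variance at most $\xi(1)/N$. Its limit is zero by (T). Therefore~\eqref{eq:step} gives
\begin{equation}\label{eq:gain}
 \ulim\bigl(H(c_{j+1})-H(c_j)\bigr)\le\ulim h_j(v_j)+Ce_j .
\end{equation}

\paragraph{Terms of order at most $d$.}
Suppose that $j\le K-2$, and consider~\eqref{eq:next}. The vector $\nabla h_j(v_j)$ is a
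function of $R_j$ and is bounded along $\cU$. So its inner product with $w$ has limit
zero.

Fix $\eps'>0$ and apply Lemma~\ref{lem:band}(i) with this tolerance. Its two strict
inequalities define an open set of tensors $D$, which depends only on the frame and on
$O_G$. Let $D$ be the first rational point of this set in a fixed enumeration, or zero
if the set is empty. Then $D$ is a function of $R_j$, and the set is nonempty along
$\cU$. Every product tensor in $O_D(w)$ has $w$ as a factor. Thus (L)
and~\eqref{eq:flat} give $\ulim O_D(w)=0$.

For each fixed member, $Z$ is independent of the frame and of $O_{G-D}$. Gaussian
concentration in $Z$ and (T) show that, along $\cU$,
\[
 O_{G-D}(w)+M_Z(w)\le F(G-D;c_j,v_j,\{0\})+\eps'
 \le\GS(\zeta_{j+1},\Delta_{j+1})+2\eps'.
\]
Use~\eqref{eq:replace} to pass from $M_Z$ to $M_G$, and let $\eps'\downarrow0$. We obtain
\begin{equation}\label{eq:head}
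 \ulim h_{j+1}(v_{j+1})\le\GS(\zeta_{j+1},\Delta_{j+1})+Ce_j .
\end{equation}
Concentration of the maximum of $h_0$ also gives
$\ulim h_0(v_0)\le\GS(\zeta_0,\Delta_0)$.

\paragraph{Summation.}
We have $\sum_je_j\le\theta(2+K\theta^2)\le4\theta$. Since $c_K=x$ in $\mathcal H$,
equations~\eqref{eq:gain} and~\eqref{eq:head} yield
\[
 \ulim H(x)=\ulim H(c_K)\le\sum_j\GS(\zeta_j,\Delta_j)+C\theta\le E_d+C\theta .
\]
The constant does not depend on $\theta$, so a small $\theta$
contradicts~\eqref{eq:success}. This proves (b).

\paragraph{Query accounting.}
An order-$r$ call consists of $O(N^r)$ measurements. Conversely, let $r<d$. Each partial
derivative of order at most $d$ is a derivative of order at most $d-r$ of an entry of
the order-$r$ answer. That entry is a polynomial of degree at most $P$. Interpolate it
on $(P+1)^{d-r}$ points in each of the $\binom N{d-r}$ coordinate planes of dimension
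$d-r$ through the query point. This simulates an order-$d$ call by $O(N^{d-r})$
order-$r$ calls.

Part (a) for $d$ and part (b) for $d-1$ now give the stated complexities. Part (a) for
$d$ and part (b) for $d+1$ give $E_d\le E_{d+1}$. For $d\ge P$, the partition with one
block gives $E_d\ge\OPT$.\hfill$\square$

\medskip
Theorem~\ref{thm:location} concerns only the formulas~\eqref{eq:CS}--\eqref{eq:Ed} and is
proved in Appendix~\ref{app:location}.

\section{Discussion and limitations}\label{sec:discussion}
Above $\ALG$, the query exponent takes only integer values. For $d\ge2$, all budgets
between $\omega(N^d)$ and $o(N^{d+1})$ measurements reach the same energy, and general
measurements do no better than function values. Theorem~\ref{thm:location}(b) also
limits oracle arguments for the hardness of exceeding $\ALG$: when $\ALG<\OPT$, no
lower bound beyond order $N^5$ can hold for all energies above $\ALG$.

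The algorithms maximize polynomials of degree $d$ exactly, so they do not show that
$\ALG$ can be exceeded in polynomial time. The lower bound gives no explicit value of
$\delta$. We do not determine the complexity at $E=E_d$, nor whether all intermediate
thresholds are distinct. The Gaussian law matters, since one exact measurement can
reveal an entire array of signs. We do not treat Ising spins or mixtures of infinite
degree.

\begingroup\small
\begin{thebibliography}{99}
\bibitem{chensen} W.-K. Chen and A. Sen. Parisi formula, disorder chaos and fluctuation
for the ground state energy in the spherical mixed $p$-spin models.
\emph{Comm. Math. Phys.}, 2017. arXiv:1512.08492.
\bibitem{jt} A. Jagannath and I. Tobasco. Low temperature asymptotics of spherical mean
field spin glasses. \emph{Comm. Math. Phys.}, 2017.
\bibitem{subag} E. Subag. Following the ground states of full-RSB spherical spin
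glasses. \emph{Comm. Pure Appl. Math.}, 2021.
\bibitem{ems} A. El Alaoui, A. Montanari and M. Sellke. Optimization of mean-field spin
glasses. \emph{Ann. Probab.}, 2021.
\bibitem{hs} B. Huang and M. Sellke. Tight Lipschitz hardness for optimizing mean field
spin glasses. \emph{FOCS}, 2022. arXiv:2110.07847.
\bibitem{hsmulti} B. Huang and M. Sellke. Algorithmic threshold for multi-species
spherical spin glasses. arXiv:2303.12172.
\bibitem{source} H. Zhang, W. Wu, F. Zhang, C. Zhang, C. Zheng, C. Fang, H. Li and
Z. Lin. Matching randomized first-order bounds for higher-order smooth nonconvex
optimization. arXiv:2610.17074.
\bibitem{abc} A. Auffinger, G. Ben Arous and J. \v Cern\'y. Random matrices and
complexity of spin glasses. \emph{Comm. Pure Appl. Math.}, 2013.
\bibitem{survey} A. Montanari. Spin glass concepts in computer science, statistics, and
learning. arXiv:2602.23326.
\bibitem{gjw} D. Gamarnik, A. Jagannath and A. Wein. Low-degree hardness of random
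optimization problems. \emph{FOCS}, 2020.
\bibitem{ms} A. Montanari and E. Subag. Tight Lipschitz hardness for solving random
polynomial equations. arXiv:2611.28390.
\bibitem{ser} M. Simchowitz, A. El Alaoui and B. Recht. Tight query complexity lower
bounds for PCA via finite sample deformed Wigner law. \emph{STOC}, 2018.
\bibitem{kw} P. Kacham and D. Woodruff. Lower bounds on adaptive sensing for matrix
recovery. \emph{NeurIPS}, 2023.
\bibitem{cliques} U. Feige, D. Gamarnik, J. Neeman, M. R\'acz and P. Tetali. Finding
cliques using few probes. \emph{Random Structures Algorithms}, 2020.
\bibitem{bolthausen} E. Bolthausen. An iterative construction of solutions of the TAP
equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.}, 2014.
\bibitem{landscapes} E. Subag. Free energy landscapes in spherical spin glasses.
\emph{Duke Math. J.}, 2024.
\bibitem{constructive} B. Huang and M. Sellke. A constructive proof of the spherical
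Parisi formula. arXiv:2311.15495.
\bibitem{bms} J. Balogh, R. Morris and W. Samotij. Independent sets in hypergraphs.
\emph{J. Amer. Math. Soc.}, 2015.
\bibitem{st} D. Saxton and A. Thomason. Hypergraph containers. \emph{Invent. Math.},
2015.
\bibitem{lt} M. Ledoux and M. Talagrand. \emph{Probability in Banach Spaces}. Springer,
1991.
\bibitem{fk} A. Frieze and R. Kannan. Quick approximation to matrices and applications.
\emph{Combinatorica}, 1999.
\bibitem{es} G. Elek and B. Szegedy. A measure-theoretic approach to the theory of dense
hypergraphs. \emph{Adv. Math.}, 2012.
\end{thebibliography}
\endgroup

\appendix
\section{Innovations and lists}\label{app:lists}
\subsection{Proof of Lemma~\ref{lem:innov}}
Let $\Pi_t$ be the projection after $t$ measurements. Let $e_t$ be the normalized
component of the $t$th measured tensor orthogonal to the earlier ones, with $e_t=0$ if
that component vanishes. Given the past, the new answer is equivalent to $\ip G{e_t}$.
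Orthogonal components of a standard Gaussian are independent. By induction,
$(I-\Pi_t)G$ is therefore a standard Gaussian in $\ker\Pi_t$, conditionally on the
record at time $t$. This proves the first assertion.

It also shows that $\ip G{e_t}$ is conditionally $N(0,\|e_t\|^2)$. Now
$G-Z=\Pi G-\Pi G'$. Integrating over $G'$ and then over the successive innovations gives,
for fixed $A\in\cT$,
\[
 \E\exp\bigl(\ip{G-Z}A-\|\Pi A\|^2\bigr)=1 .
\]
Let $\lambda\ge1$. Take $A=\pm\lambda\sqrt N\,y$, where the factors of $y$ range over a
$\lambda^{-2}$-net of the unit ball with at most $(3\lambda^2)^N$ points. By Markov's
inequality and a union bound, outside an event of probability $2Pe^{-N}$,
\[
 \frac{|\ip{G-Z}y|}{\sqrt N}\le\lambda\|\Pi y\|^2+\frac{P\log(3\lambda^2)+1}\lambda
\]
for all these $y$. Passing to an arbitrary product tensor changes the right side by at
most $2P/\lambda$. It changes the left side by at most $C\lambda^{-2}$ on the
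event~\eqref{eq:inj} for $G$ and $Z$. Choose $\lambda$ large, and then
$\eta=\eps/(2\lambda)$.\hfill$\square$

\subsection{Proof of Lemma~\ref{lem:list}}
We prove the following statement by induction on $k\ge0$, simultaneously for all
$k\le p\le P$.
\begin{quote}
For all $\eta,\beta>0$ there is $\delta>0$ such that the following holds for large $N$.
If $0\preceq\Pi\preceq I$ acts on $(\R^N)^{\otimes p}$ and $\tr\Pi\le\delta N^k$, then
there is a set $\cN$ of at most $e^{\beta N}$ unit vectors such that
$\ip y{\Pi y}\le(2p+2)\eta$ for every product tensor $y$ with at least $k$ factors
$\eta$-orthogonal to $\cN$.
\end{quote}
For $k=0$ take $\delta=\eta$ and $\cN=\emptyset$. For $k\ge1$, choose $\sigma$ and then
$\eta'$ so that
\[
 p/\sigma^2\le\beta/2,\qquad(1+\sigma^2)^p(2p+2)\eta'\le\eta^2/8,
\]
and put $\beta'=\beta\eta'^2/2$.

\emph{Partial traces.}
For a nonempty set $S$ of slots let $\Pi_S=N^{-|S|}\tr_S\Pi$, where $\tr_S$ is the
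partial trace. Then $0\preceq\Pi_S\preceq I$ and
$\tr\Pi_S\le\delta N^{\max\{k-|S|,0\}}$. For small $\delta$, the induction hypothesis
with $(\eta',\beta')$ applies to each $\Pi_S$. Let $\cN'$ be the union of the resulting
sets. Call a tuple $(y_1,\dots,y_p)$ in the unit ball \emph{regular} if
\[
 \ip{y_{S^c}}{\Pi_Sy_{S^c}}\le(2p+2)\eta'\quad\text{for all }S\ne\emptyset,
 \qquad y_{S^c}=\bigotimes_{i\notin S}y_i .
\]
A tuple with $k$ factors $\eta'$-orthogonal to $\cN'$ is regular.

\emph{Regular tuples have few images.}
Let $z_i=y_i+\sigma g_i/\sqrt N$ with independent standard Gaussian vectors $g_i$. Let
$\mu_y$ be the law of $(z_i)$, and write $z=\bigotimes_iz_i$. Expand $z-y$ according to
the set $S$ of noisy slots. Cross terms have mean zero, so for a regular tuple
\[
 \E\|\Pi(z-y)\|^2\le\E\ip{z-y}{\Pi(z-y)}
 =\sum_{S\ne\emptyset}\sigma^{2|S|}\ip{y_{S^c}}{\Pi_Sy_{S^c}}\le\eta^2/8 .
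\]
The set $B_y=\{(z_i):\|\Pi z-\Pi y\|\le\eta/2\}$ thus has $\mu_y(B_y)\ge1/2$. Also
$\int(d\mu_y/d\mu_0)^2d\mu_0\le e^{pN/\sigma^2}$, so Cauchy--Schwarz gives
$\mu_0(B_y)\ge\frac14e^{-\beta N/2}$. Tuples whose images $\Pi y$ are more than $\eta$
apart have disjoint sets $B_y$. Hence the images of regular tuples have an $\eta$-net
$\mathcal A$ of at most $4e^{\beta N/2}$ tensors, each of norm at most one.

\emph{The list.}
Let $\cN$ contain $\mathcal L(A)$ for each $A\in\mathcal A$. For each subspace spanned by
at most $\eta'^{-2}$ elements of $\cN'$, add a $\frac12$-net of its unit sphere. For
large $N$,
\[
 |\cN|\le4P^2Ne^{\beta N/2}+\bigl(5(2^pe^{\beta'N}+1)\bigr)^{1/\eta'^2}\le e^{\beta N}.
\]
Suppose that $y_i$ is $\eta$-orthogonal to $\cN$. Start from $V=\{0\}$. As long as some
$e\in\cN'$ has $|\ip e{y_i-\Proj_Vy_i}|>\eta'$, add $e$ to $V$. Each addition lowers the
squared norm of the residual by more than $\eta'^2$, so there are at most $\eta'^{-2}$
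additions. The final residual $y_i'$ is $\eta'$-orthogonal to $\cN'$. Since $\cN$
contains a $\frac12$-net of the unit sphere of $V$, we have $\|y_i-y_i'\|\le2\eta$.

Doing this in $k$ slots gives a regular tuple whose product $y'$ satisfies
$\|y-y'\|\le2p\eta$. Choose $A\in\mathcal A$ within $\eta$ of $\Pi y'$.
By~\eqref{eq:flat},
\[
 \ip y{\Pi y}\le|\ip yA|+\|A-\Pi y'\|+\|y-y'\|\le(2p+2)\eta .
\]
This completes the induction.

To obtain the lemma, apply the statement with $k=d+1$ and $\beta/2$ to the diagonal
blocks of $\Pi$ of degrees above $d$, and take the union of the sets. Zero blocks need
no vectors. For measurability, fix sets for a finite $\eta$-net of the admissible blocks
in operator norm, and use the first net point within distance $\eta$. This adds $\eta$ to
the bound.\hfill$\square$

\section{Construction of the adapted path}\label{app:path}
\subsection{The spaces $\cV(R)$ are closed}
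Linearity follows by merging advice. For completeness, it suffices to sum in $\cV(R)$ a
series of vectors $y_i=f_i(R,\alpha_i)$ with $\|y_i\|_{\mathcal H}\le2^{-i}$. After
truncation we may assume that $\|y_i\|\le2^{-i}$ everywhere.

Let $\ell$ be the largest integer in $[1,n]$ for which the code of
$(\alpha_1,\dots,\alpha_\ell)$ is at most $e^{N/\ell}$, and let $\ell=0$ if there is
none. For each fixed $l$ we have $\ell\ge l$ along $\cU$. So the code of
$(\alpha_1,\dots,\alpha_\ell)$ is advice, and $\sum_{i\le\ell}y_i\in\cV(R)$. In
$\mathcal H$, this vector is within $2^{-l}$ of the $l$th partial sum for every $l$.

\subsection{Proof of Proposition~\ref{prop:path}}
We construct advised procedures $\mathsf A_j$ and random times
$0=t_0\le t_1\le\dots\le T$. Put $\cW_0=\{0\}$ and $\cW_{j+1}=\cV(R_j)$. The invariant is
that $v_0,\dots,v_{j-1}\in\cW_j$ and $c_j=\Proj_{\cW_j}x$ in $\mathcal H$. We stop when
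$c_j=x$ in $\mathcal H$. Suppose that this has not yet happened.

\emph{A chain of subspaces.}
Any random integer $t\in[t_j,T]$ can be supplied as advice, because $T$ is polynomial in
$N$. Consider the following advised procedure. It runs $\mathsf A_{j-1}$ (nothing if
$j=0$), makes an order-$d$ call at $c_j$, and continues the original algorithm through
its $t$th measurement. The original algorithm ignores the added calls. Write $R(t)$ and
$\Pi(t)$ for the record and the projection, and put $\cV(t)=\cV(R(t))$.

These spaces contain $\cW_j$, and $x\in\cV(T)$. They increase with $t$, and they agree
for times that are equal along $\cU$. Since $\min\{t,t'\}$ equals $t$ or $t'$ along
$\cU$, they form a chain.

Call $t$ \emph{early} if $\|\Proj_{\cV(t)}x-c_j\|_{\mathcal H}\le\theta$, and
\emph{late} otherwise. If $T$ is early, set $t_{j+1}=T$ and $u_j=0$, and go to the last
step below. Suppose now that $T$ is late. Let $\cV^-$ be the closure of the union of
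$\cW_j$ and all early spaces, and let $\cV^+$ be the intersection of all late spaces.
Every early space is contained in every late space, so $\cV^-\subseteq\cV^+$. Put
\[
 u_j=\Proj_{\cV^+}x-\Proj_{\cV^-}x,
\]
and choose a representative whose norm is everywhere at most $\|u_j\|_{\mathcal H}$.
Then $u_j\perp\cV^-$. Projections converge strongly along a chain. Hence
\begin{equation}\label{eq:cut}
 \|\Proj_{\cV^-}x-c_j\|_{\mathcal H}\le\theta,\qquad
 \|\Proj_{\cV(t')}x-\Proj_{\cV^+}x\|_{\mathcal H}\le\theta
 \quad\text{for some late }t'.
\end{equation}

\emph{Stopping before detection.}
Let $\tau$ be the least integer $t\in[t_j,T-1]$ such that $u_j$ is not $\eta$-orthogonal
to $\cN(\Pi(t+1))$. Put $\tau=T$ if there is none. We claim that $\tau$ is late.

Suppose that it is early. Then $\tau<T$ along $\cU$, and $u_j\perp\cV(\tau)$. A
measurement is chosen before its answer is seen, so $\Pi(\min\{\tau+1,T\})$ is a
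function of $R(\tau)$. By (L), $u_j$ is $\eta$-orthogonal to its list along $\cU$. This
contradicts the definition of $\tau$.

Set $t_{j+1}=\min\{\tau,t'\}$, which is late. On the event $t_{j+1}>t_j$, the vector
$u_j$ is $\eta$-orthogonal to $\cN(\Pi(t_{j+1}))$ by the definition of $\tau$. It is also
$\eta$-orthogonal to $\cN(\Pi(t_j))$ along $\cU$. For $j=0$ this list is empty, because a
call at the origin measures only degrees at most $d$. For $j\ge1$ it is a function of
$R_{j-1}$, and (L) applies because $u_j\perp\cW_j$.

\emph{The increment.}
Put $v_j=\Proj_{\cV(t_{j+1})}x-c_j$ and $\Delta_j=\|v_j\|_{\mathcal H}^2>0$. If $T$ is
early, then $\Delta_j\le\theta^2$ and $c_j+v_j=x$. If $T$ is late, then
$\Delta_j>\theta^2$, and by~\eqref{eq:cut} $v_j$ is the orthogonal sum of $u_j$ and two
vectors of norm at most $\theta$. In both cases (iii) holds.

Choose a representative of $v_j$ computed from $R(t_{j+1})$ and advice. Project it
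orthogonally to $v_0,\dots,v_{j-1}$ and rescale it to norm $\sqrt{\Delta_j}$, using a
measurable default direction if the projection vanishes. Its class does not change,
since $v_j\perp\cW_j$. Let $\mathsf A_j$ be the procedure for the time $t_{j+1}$,
followed by this computation. The normalization is performed for every value of the
advice, which gives (i). The computation makes no measurements, so
$\Pi_j=\Pi(t_{j+1})$ and $\cW_{j+1}=\cV(t_{j+1})$. The invariant follows, and so does
(ii).

The numbers $\Delta_j$ sum to at most one, and all but the last exceed $\theta^2$. The
construction therefore stops with $K\le\theta^{-2}+1$ and
$\sum_j\Delta_j=\|x\|_{\mathcal H}^2=1$.\hfill$\square$

\section{Uniform control of bands}\label{app:band}
This appendix proves Lemma~\ref{lem:band}, for all mixtures $\xi$.

\subsection{Nets and the upper estimate}
For $0<r<1/2$ there is a set of at most $(C/r)^{2N}$ frames such that every frame is the
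image of one of them under an orthogonal map $V$ with $\|V-I\|_{\rm op}\le r$. To see
this, take a net of orthonormal pairs and match nearby pairs by two plane rotations.
Rotation invariance of $\widetilde G$ gives
\begin{equation}\label{eq:net}
 |F(A;Vc,Vv,\{0\})-F(A;c,v,\{0\})|\le Cr\|A\|_\inj/\sqrt N .
\end{equation}

For a fixed frame, $\E F(G;c,v,\{0\})\to\GS(\zeta,\Delta')$ by~\eqref{eq:cov}. By
concentration, the set of $A$ with $F(A;c,v,\{0\})\le\GS(\zeta,\Delta')+\eps/2$ has
Gaussian measure at least $1/2$ for large $N$. By the Gaussian isoperimetric inequality,
the distance from $G$ to this set exceeds $s$ with probability at most $e^{-s^2/2}$.
Taking $s=C\sqrt{N\log(1/r)}$ supplies a tensor $D$ of norm at most $s$ for all frames of
the net, outside an event of probability $e^{-N}$. By~\eqref{eq:inj}
and~\eqref{eq:net} with $A=G-D$, passing to an arbitrary frame costs at most
$Cr\sqrt{\log(1/r)}$. This is below $\eps/2$ for small $r$, which proves (i).

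\subsection{Reduction of the lower estimate to replicas}
We use Subag's uniform concentration argument~\cite{landscapes}. With independent
standard Gaussians $\widetilde G_1,\dots,\widetilde G_k$, put
\[
 F_k(A;c,v)=\E\max_{w_1,\dots,w_k}\frac1k\sum_{i=1}^k
 \{O_A(w_i)+M_{\widetilde G_i}(w_i)\},
\]
where the $w_i\in\Sigma$ are pairwise orthogonal. We show that (ii) follows from
\begin{equation}\label{eq:replica}
 \liminf_{N\to\infty}\E F_k(G;c,v)\ge\GS(\zeta,\Delta')\qquad\text{for every fixed }k.
\end{equation}
By~\eqref{eq:cov}, the linear functionals $A\mapsto O_A(w_i)$ are pairwise orthogonal.
Hence $F_k$ is $C/\sqrt{kN}$-Lipschitz. It also satisfies~\eqref{eq:net}, with a constant
independent of $k$. Choose $r$ small and then $k$ large. Concentration and a union bound
over the net give $F_k(G;c,v)\ge\GS(\zeta,\Delta')-\eps/2$ for all frames, with
probability at least $1-Ce^{-N}$.

Given $U$, let $U'=U+\Span\{c,v\}$. Each $w_i$ is within $2\|\Proj_{U'}w_i\|$ of
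$\Sigma\cap U^\perp$, and $\sum_i\|\Proj_{U'}w_i\|^2\le n_0+2$. Cauchy--Schwarz
and~\eqref{eq:inj} give
\[
 F(G;c,v,U)\ge F_k(G;c,v)-C\sqrt{(n_0+2)/k}.
\]
This proves (ii) for large $k$.

\subsection{Proof of the replica bound}
Restrict to $\{c,v\}^\perp$ and rescale so that $\Delta'=1$. The change of dimension by a
bounded amount does not affect limits. We then have Hamiltonians $H_i=O+M_i$ with
mixture $\zeta$, where $O,M_1,\dots,M_k$ are independent and $O$ has no linear term. It
suffices to find, with probability tending to one, orthonormal vectors $w_i$ with
$H_i(w_i)\ge\GS(\zeta,1)-\eps$, for arbitrary $\eps>0$. Uniform integrability follows
from~\eqref{eq:inj}.

\emph{The case $\mathsf M=\emptyset$.}
We use \cite[Corollary~1.7 and Remark~1.8]{constructive}. For a mixture with no linear
term, fixed $k$ and any $\eps'>0$, with probability tending to one there are $k$ unit
vectors whose pairwise inner products are at most $\eps'$ in absolute value and whose
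energies are within $\eps'$ of the maximum. Orthonormalizing them
gives~\eqref{eq:replica}. Thus part (ii) of the lemma holds for every mixture whenever
$\mathsf M=\emptyset$.

\emph{Removing the field.}
For the general case put
\[
 V(\rho,\kappa)=\GS\bigl(\kappa t+\zeta(\rho+t)-\zeta(\rho)-\zeta'(\rho)t,\ 1-\rho\bigr).
\]
Then $V(0,\zeta'(0))=\GS(\zeta,1)$ and $V(\rho,\kappa)\le V(\rho,0)+\sqrt\kappa$. We claim
that
\begin{equation}\label{eq:slice}
 V(\rho,\kappa)\le\sup_{\rho'\in[\rho,1]}
 \Bigl\{\sqrt{\kappa(\rho'-\rho)}+V\bigl(\rho',\zeta'(\rho')-\zeta'(\rho)\bigr)\Bigr\}.
\end{equation}
Condition on the field, whose squared norm tends to $\kappa$. Consider the slice on which
the coordinate along the field is $\pm\sqrt{\rho'-\rho}$, using any direction if
$\kappa=0$. On this slice the nonlinear part is a constant of variance $O(1/N)$, plus a
Hamiltonian with mixture $\zeta(\rho'+t)-\zeta(\rho')-\zeta'(\rho)t$ on the sphere of
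squared radius $1-\rho'$. Concentration on finitely many slices and the Lipschitz bound
from~\eqref{eq:inj} prove~\eqref{eq:slice}.

Iterate~\eqref{eq:slice} with summable errors, starting from $\rho_0=0$ and
$\kappa_0=\zeta'(0)$. The points $\rho_l$ are nondecreasing and bounded, so the fields
$\kappa_{l+1}=\zeta'(\rho_{l+1})-\zeta'(\rho_l)$ tend to zero. For some finite $L$,
\begin{equation}\label{eq:peel}
 \GS(\zeta,1)<\sum_{l<L}\sqrt{\kappa_l(\rho_{l+1}-\rho_l)}+V(\rho_L,0)+\eps/2 .
\end{equation}
The right side is continuous in the points $\rho_l$, by~\eqref{eq:inj}. We may therefore
assume that $0=\rho_0<\dots<\rho_L<1$.

\emph{Constructing the replicas.}
For $i=1,\dots,k$ in turn, run the algorithm of Proposition~\ref{prop:alg} on $H_i$, with
$d=1$ and the points $\rho_l$. Run it inside $X^\perp$, where $X$ is the span of all
increments of the earlier runs. Those runs observed values and gradients at points of
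$X$. Such observations have zero covariance with $H_i(w)$ for $w\in X^\perp$, because
the shared part $O$ has no linear term. By the conditioning argument of
Lemma~\ref{lem:innov}, the restriction of $H_i$ to $X^\perp$ is conditionally a
Hamiltonian with mixture $\zeta$. We obtain orthogonal points $x_i$ of squared norm
$\rho_L$, with $H_i(x_i)$ at least the sum in~\eqref{eq:peel} minus $\eps/4$.

Finally, apply the known case of (ii) to each $H_i$, with the frame $(x_i,0)$,
$\Delta'=1-\rho_L$, $\mathsf O=\{(0,b):b\ge2\}$ and $\mathsf M=\emptyset$. It gives, in
turn, vectors $y_i$ of squared norm $1-\rho_L$ that are orthogonal to $x_1,\dots,x_k$, to
$y_1,\dots,y_{i-1}$ and to $\nabla H_i(x_i)$, with
\[
 H_i(x_i+y_i)-H_i(x_i)\ge V(\rho_L,0)-\eps/4 .
\]
The vectors $w_i=x_i+y_i$ are orthonormal and have the required energies.\hfill$\square$

\section{Locating the thresholds}\label{app:location}
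This appendix proves Theorem~\ref{thm:location}. Assume that $\gamma_1=0$, and put
$s=\sqrt{\xi''}$ and $\psi=1/s$. Formula~\eqref{eq:CS} shows that $\GS$ increases with the
coefficients of the mixture. Jensen's inequality in~\eqref{eq:CS}, with equality for
constant $\phi$, gives
\begin{equation}\label{eq:quad}
 \GS(\kappa t+\sigma^2t^2/2,\Delta)=\sqrt{\kappa\Delta+\sigma^2\Delta^2}.
\end{equation}
By telescoping, $E_d\le\ALG$ follows if every block of every partition satisfies
\begin{equation}\label{eq:criterion}
 2\GS(\zeta_j,\Delta_j)+\kappa_{j+1}\psi(q_{j+1})
 \le\kappa_j\psi(q_j)+2\int_{q_j}^{q_{j+1}}s,
\end{equation}
where $\kappa_0\psi(0)=0$. This inequality holds for $j=0$ whenever $\zeta_0=0$, since
$s$ is nondecreasing.

\subsection{Orders one and two}
For $d=1$, uniform partitions and~\eqref{eq:quad} give Riemann sums for $\ALG$, so
$E_1\ge\ALG$. For $d=2$ and $s(q_j)>0$, use the constant $\phi=\psi(q_j)$
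in~\eqref{eq:CS}. It gives
$2\GS(\zeta_j,\Delta_j)\le\kappa_j\psi(q_j)+2\Delta_js(q_j)$. Also
\[
 \kappa_{j+1}\psi(q_{j+1})=\int_{q_j}^{q_{j+1}}\frac{s^2-s(q_j)^2}{s(q_{j+1})}
 \le2\int_{q_j}^{q_{j+1}}(s-s(q_j)).
\]
If $s(q_j)=0$, then $j=0$ and $\zeta_0=0$. So~\eqref{eq:criterion} holds in all cases,
and (a) follows from $E_1\le E_2$.

\subsection{Order five exceeds the algorithmic threshold}
Suppose that $\ALG<\OPT$. If $\psi$ were concave on $(0,1]$, it would be bounded and
admissible in~\eqref{eq:CS}, which would give $\OPT\le\ALG$. Hence $P\ge3$ and
$\psi''(q)>0$ for some $q\in(0,1)$.

Take $d=5$. For small $\Delta$, use the blocks $[q,q+\Delta]$ and
$[q+\Delta,q+\Delta+\Delta^3]$, and let the mesh tend to zero elsewhere.
By~\eqref{eq:quad}, the fine blocks contribute in the limit at least their share of
$\int s$.

On the first special block write $J=\zeta_j''$ and $\chi=J^{-1/2}$. Since
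$\chi''(0)=\psi''(q)>0$, the second differences of $\chi-\phi$ with step $\Delta/3$ are
at least $c\Delta^2$, for some $c>0$ and all concave $\phi$. So
$|\chi-\phi|\ge c\Delta^2/4$ on a set of measure at least $\Delta/3$. Using
$\phi\le\chi+|\chi-\phi|$, we find
\[
 2\GS(\zeta_j,\Delta)-2\int_0^\Delta\sqrt J
 \ge\inf_\phi\int_0^\Delta\frac{J(\phi-\chi)^2}\phi\ge c'\Delta^5
\]
for some $c'>0$. The field passed to the next block is $\kappa=O(\Delta^5)$. With
$\sigma=s(q+\Delta)$, the loss from truncation is
\[
 \int_0^\Delta\bigl(s(q+t)-\sqrt{J(t)}\bigr)dt=\frac\kappa{2\sigma}+O(\Delta^6).
\]
By~\eqref{eq:quad}, the second special block contributes at least
\[
 \sqrt{\kappa\Delta^3+\sigma^2\Delta^6}=\sigma\Delta^3+\frac\kappa{2\sigma}+O(\Delta^7),
\]
and its share of $\int s$ is $\sigma\Delta^3+O(\Delta^6)$. The terms $\kappa/(2\sigma)$
cancel. Thus $E_5\ge\ALG+c'\Delta^5/2-O(\Delta^6)$, which exceeds $\ALG$ for small
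$\Delta$.

\subsection{The last threshold is strict}
Continue to assume that $\ALG<\OPT$. Let $\phi_*$ minimize~\eqref{eq:CS} for $(\xi,1)$,
and put
\[
 \bar g(t)=\xi'(t)-\int_0^t\phi_*^{-2},\qquad g(u)=\int_u^1\bar g .
\]
By \cite[Theorem~2]{chensen}, $\bar g(1)=0$ and $g\ge0$. Moreover, $g$ vanishes on the
support of the measure with distribution function $-\phi_*'$.

We claim that $\phi_*$ is strictly decreasing. Otherwise it is constant on a maximal
interval $[0,q_*]$ with $q_*>0$. The conditions above give $g(q_*)=\bar g(q_*)=0$. On
$[0,q_*]$ the function $\bar g$ is strictly convex and vanishes at both ends. Hence
$g(0)<0$, a contradiction.

Take $d=P-1$. Then $\xi''(q_j+t)-\zeta_j''(t)=\omega t^{P-2}$, where
$\omega=P(P-1)\gamma_P^2>0$. Testing each block with $\phi_*(q_j+\cdot)$ gives
\[
 2\sum_j\GS(\zeta_j,\Delta_j)\le2\OPT-\omega\sum_j\int_0^{\Delta_j}
 t^{P-2}\bigl(\phi_*(q_j+t)-\phi_*(q_{j+1})\bigr)dt .
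\]
For each $\rho>0$, compactness shows that the subtracted sum is bounded below by a
positive constant on all partitions of mesh at least $\rho$.

For mesh below $\rho$, test each block with the constant $\psi_\eta(q_j)$, where
$\psi_\eta=(\xi''+\eta)^{-1/2}$. Since $\psi_\eta$ is nonincreasing and uniformly
continuous,
\[
 2\sum_j\GS(\zeta_j,\Delta_j)
 \le\sum_j\int_{q_j}^{q_{j+1}}\Bigl(\xi''\psi_\eta(q_j)+\frac1{\psi_\eta(q_j)}\Bigr)
 \le2\int_0^1\sqrt{\xi''+\eta}+o_{\rho\to0}(1).
\]
For small $\eta$ and then small $\rho$, this is at most $\ALG+\OPT$. Thus
$E_{P-1}<\OPT$, which completes (b).

\subsection{Pure models}
Let $\xi(t)=t^p$ with $p\ge3$. Then $\psi$ is unbounded, so $\phi_*\ne\psi$ and
\[
 2(\OPT-\ALG)=\int_0^1\frac{\xi''(\phi_*-\psi)^2}{\phi_*}>0 .
\]
With (b) and $E_p=\OPT$, this gives $E_{\min\{p,5\}}>\ALG$. The case $p=3$ now follows
from (a). It remains to verify~\eqref{eq:criterion} for $(p,d)=(4,3)$ and for $p\ge5$,
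$d=4$. In both cases $\zeta_0=0$, so we consider a block $[a,b]$ with $a>0$.

\paragraph{The case $p=4$, $d=3$.}
By homogeneity we may take $\xi''(q)=q^2$. In the variable $q$ we have
$\zeta_j''=q^2-(q-a)^2$. The affine function $\phi=(a+b-q)/(ab)$ equals $\psi(a)$ at
$a$, and
\[
 \zeta_j''\phi+\frac1\phi+\frac{(q-a)^2}b-2q
 =\frac{(q-a)^2(b-q)}{ab}\Bigl(\frac{b-q}{a+b-q}-1\Bigr)\le0 .
\]
Integration gives~\eqref{eq:criterion}.

\paragraph{The case $p\ge5$, $d=4$.}
Put $m=p-2$ and substitute $q=a(1+t/m)$, with $t\in[0,\Delta]$. After division by
$\xi''(a)$, the functions $\xi''$ and $\zeta_j''$ become
\[
 S(t)=(1+t/m)^m,\qquad J(t)=1+t+\mu t^2,\qquad
 \mu=\frac{m-1}{2m}\in\Bigl[\frac13,\frac12\Bigr].
\]
It suffices to find a positive decreasing affine function $\phi$ with $\phi(0)\le1$ and
\begin{equation}\label{eq:GL}
 \Gamma:=\int_0^\Delta\frac{(1-\phi\sqrt J)^2}\phi\le
 \Lambda:=\int_0^\Delta\Bigl(2\sqrt S-2\sqrt J-\frac{S-J}{\sqrt{S(\Delta)}}\Bigr).
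\end{equation}
Write $h=\Delta/2$.

\emph{A lower bound for $\Lambda$.}
Let $S_0=J+\nu t^3\le S$ be the cubic Taylor polynomial of $S$, so that
$\nu=\mu(4\mu-1)/3$. The function $z\mapsto2\sqrt z-z/\sqrt{S(\Delta)}$ increases on
$[0,S(\Delta)]$. We may therefore replace $S(t)$ by $S_0(t)$, and then $S(\Delta)$ by
$S_0(\Delta)$, without increasing $\Lambda$. Using
$2(\sqrt{S_0}-\sqrt J)\ge(S_0-J)/\sqrt{S_0}$ and integrating by parts,
\[
 \Lambda\ge\int_0^\Delta\nu t^3\bigl(S_0(t)^{-1/2}-S_0(\Delta)^{-1/2}\bigr)dt
 =\int_0^\Delta\frac{\nu t^4S_0'}{8S_0^{3/2}}\,dt .
\]
We have $\mu\ge1/3$ and $9\nu\ge\mu$. Comparing coefficients gives
$(1+t/3)S_0'\ge S_0$ and $S_0\le27\nu(1+t/3)^3$. Also $27\nu\ge72\mu^4$, because the
concave function $4\mu-1-8\mu^3$ is nonnegative at $1/3$ and at $1/2$. Jensen's
inequality for the density $5t^4/\Delta^5$ now gives
\begin{equation}\label{eq:Lambda}
 \Lambda\ge\frac{\sqrt{27\nu}}{216}\int_0^\Delta\frac{t^4\,dt}{(1+t/3)^{5/2}}
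 \ge\frac{\mu^2\Delta^5}{180}\cdot\frac{\sqrt2}{(1+5h/9)^{5/2}}.
\end{equation}

\emph{The test function.}
We have $J'^2\le4\mu J=2JJ''\le3J'^2$. Thus $\sqrt J$ and $1/\sqrt J$ are both convex,
and the slope of $\sqrt J$ lies in $(0,\sqrt\mu]$. Put $t=h(1+u)$. Let $L=L_0(1+ru)$ be
the secant of $\sqrt J$ through the points $u=\pm1/\sqrt3$. Then $L_0^2\ge J(h)$ and
$0<L_0r\le\sqrt\mu\,h$, so
\begin{equation}\label{eq:L0}
 L_0^2(1-r^2)\ge1+h,\qquad L_0^2(1-r^2/3)\ge(1+h/3)(1+2h/3).
\end{equation}
In particular $0<r<1$. Take
\[
 \phi=\frac{1-ru}{L_0(1-r^2/3)} .
\]
This is the secant of $1/\sqrt J$ through the same two points. It is positive and
decreasing, and by convexity its value at $t=0$ is at most one.

\emph{An upper bound for $\Gamma$.}
The two convexity properties show that $\phi\sqrt J$ lies between $1$ and
$\phi L=(1-r^2u^2)/(1-r^2/3)$, both between the nodes and outside them. Therefore
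\[
 \Gamma\le\frac{\Delta L_0r^4}{1-r^2/3}\int_0^1\frac{(u^2-1/3)^2}{1-r^2u^2}\,du
 =\frac{4\Delta L_0r^4}{45(1-r^2/3)}\sum_{n\ge0}w_nr^{2n},
\]
where
\[
 w_n=\frac{5(4n^2+4n+3)}{(2n+1)(2n+3)(2n+5)} .
\]
Here $w_0=1$, and $w_n\le5/(2n+7)\le5/\sqrt{48(n+1/2)}$ for $n\ge1$. Wallis's inequality
gives $\binom{2n}n4^{-n}\ge(\pi(n+1/2))^{-1/2}$. Since $5\sqrt{\pi/48}<1.3$, the series is
at most $1.3/\sqrt{1-r^2}$. With~\eqref{eq:L0} and $(L_0r)^4\le\mu^2\Delta^4/16$, we get
\begin{equation}\label{eq:Gamma}
 \Gamma\le\frac{\mu^2\Delta^5}{180}\cdot\frac{1.3}{\sqrt{1+h}\,(1+h/3)(1+2h/3)} .
\end{equation}

Comparing coefficients once more,
\[
 (1+h)(1+h/3)\ge(1+5h/9)^2,\qquad
 (1+h/3)(1+2h/3)^2\ge\tfrac{108}{125}(1+5h/9)^3 .
\]
As $1.3^2<2\cdot\frac{108}{125}$, the bounds~\eqref{eq:Lambda} and~\eqref{eq:Gamma}
imply~\eqref{eq:GL}. Hence $E_4=\ALG$ for $p\ge5$, which completes the proof of
Theorem~\ref{thm:location}.\hfill$\square$

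\end{document}
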